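# Scaling limits for random walks on critical percolation clusters of nonamenable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider critical bond percolation on a Cayley graph with a finite square diagram. By recent work on the two-point function, this includes every nonamenable Cayley graph. We prove that the incipient infinite cluster exists, that large clusters converge to the Brownian continuum random tree in both the graph and the resistance metric, and that the random walk converges to Brownian motion on the limit. On the incipient infinite cluster, the projection of the walk on the backbone has the same scaling limit as on a regular tree. The proof uses no small parameter. Its main step is to show that the traps along the backbone form an ergodic sequence.

## 1. Introduction

This paper concerns the simple random walk on a large critical percolation cluster of a Cayley graph. Our goal is to show that, under a mean-field condition which covers nonamenable groups, the cluster and the walk have the same scaling limits as on a tree.

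On a tree these limits are well understood. Kesten [Kes86] proved that the walk on the incipient infinite cluster (IIC) is subdiffusive. Croydon [Cro08] proved that the walk on a large critical Galton–Watson tree converges to Brownian motion on Aldous' continuum random tree. Ben Arous, Cabezas and Fribergh [BCF17] view the IIC as a backbone carrying a sequence of finite traps. They show that the projection of the walk on the backbone converges to a spatially subordinated Brownian motion, which is the projection of Brownian motion on a continuum random forest. Their argument rests on the independence of the traps.

On a graph with cycles the traps must avoid one another, and independence is lost. The triangle condition still gives the mean-field exponents [AN84, BA91, KN09]. It was verified on large classes of nonamenable graphs by Hutchcroft [Hut19, Hut20], and on all nonamenable quasi-transitive graphs in the preprint [OAI26]. These results give estimates up to multiplicative constants, whereas a scaling limit requires the constants to converge.

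On $\mathbb Z^d$ in high dimensions this gap has recently been closed. The IIC was constructed in [HJ04, CCHS25a], the chemical distance and the resistance were treated in [CCHS25b, CCHS26], and the limit of the cluster was found in [BH26, CCFK26]. The walk is the subject of the preprint [SL26]. This line of work starts from the lace expansion and uses Euclidean geometry. In the hyperbolic setting, the closest result is that of Archer and Croydon [AC23] on random half-planar triangulations, which have a spatial Markov property. For Cayley graphs such as those of surface groups, or the product of a tree with $\mathbb Z$, the scaling limit has to our knowledge remained open. So have the existence of the IIC and the first-order asymptotics of the cluster size.

We settle these questions by keeping the backbone-and-traps picture of [BCF17] and replacing independence by ergodicity. Any subsequential limit of large clusters has a backbone. Two such limits can be glued into a two-sided sequence of traps whose law is stationary. Frequencies computed in the forward direction depend only on one half of the sequence, and those computed backwards only on the other half. This forces the sequence to be ergodic and the limit to be unique. Uniqueness in turn implies that a large cluster, cut at a trap, falls into asymptotically independent pieces. The constants and the continuum tree are then found from closed equations.

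Several ideas are borrowed. The forward–backward argument is Hopf's [Hop39], and the use of concatenation to obtain uniqueness goes back to Bowen [Bow74]. The equation in Section 5.1 is an asymptotically exact form of the differential inequality of [AN84]. Describing branch points by mutually avoiding IICs is also a feature of [BH26, CCHS26]. We identify the limit by moments, as in [FS23], and upgrade the convergence by a lower mass bound, as in [ALW16].

## 2. Statement of Results

Let $\Gamma$ be an infinite group with identity $o$ and a finite symmetric generating set $S\not\ni o$. Let $G$ be the graph with edges $\{x,xs\}$, $s\in S$. The group acts on subgraphs of $G$ by left multiplication. Let $\mathbb P$ be Bernoulli bond percolation on $G$ at $p=p_c$. Put $\tau(x,y)=\mathbb P(x\leftrightarrow y)$ and write $\tau^j$ for the matrix powers of $\tau$. Throughout the paper we make the following assumption.

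**Assumption S.** $\tau^4(o,o)<\infty$.

Let $K$ be the cluster of $o$ and $|K|$ its number of vertices. We write $d$ for its graph distance, $R$ for its effective resistance, $B(x,r)$ for its balls, and $\operatorname{rad}(K)=\max_x d(o,x)$. Let $X$ be the simple random walk on $K$ started at $o$. The scaling parameter $n\ge1$ is real.

### 2.1. Results for large critical clusters

Let $\mathbf n$ be Itô's measure of positive Brownian excursions, normalized by $\mathbf n(\sup e>r)=1/(2r)$. The duration of $e$ then has tail $(2\pi t)^{-1/2}$. An excursion codes a rooted real tree $(\mathcal T,d,\rho)$ through $d(s,t)=e(s)+e(t)-2\min_{[s,t]}e$.

Given $A,V>0$, equip $\mathcal T$ with the measure $m$ equal to $A^2V/4$ times the image of Lebesgue measure. Let $\mathbf N$ be $4/(AV)$ times the law of $(\mathcal T,d,\rho,m)$ under $\mathbf n$.

Below, $\mathcal E_n$ is either $\{|K|\ge n^2\}$ or $\{\operatorname{rad}(K)\ge n\}$. Accordingly, $\mathcal E$ is $\{m(\mathcal T)\ge1\}$ or $\{\operatorname{rad}(\mathcal T)\ge1\}$.

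**Theorem 2.1.** *There are constants $A,V\in(0,\infty)$ and $\kappa\in(0,1]$ such that*
$$
\mathbb E|B(o,n)|\sim An,\qquad \mathbb P(\operatorname{rad}(K)\ge n)\sim\frac{2}{AVn},\qquad \mathbb P(|K|\ge n)\sim\sqrt{\frac{2}{\pi Vn}} .
$$
*Under $\mathbb P(\cdot\mid\mathcal E_n)$, the space $(K,n^{-1}d,o)$, with mass $n^{-2}$ at each vertex, converges in distribution to $\mathbf N(\cdot\mid\mathcal E)$ in the rooted Gromov–Hausdorff–Prokhorov (GHP) topology. Moreover,*
$$
n^{-1}\max_{x,y\in K}|R(x,y)-\kappa\,d(x,y)|\to0\quad\text{in probability.}
$$

Brownian motion $Y^{\mathcal T}$ on a measured real tree is the diffusion with Dirichlet form $\int|f'|^2\,d(\text{length})$ on $L^2(m)$. We always start it at the root.

**Theorem 2.2.** *There is $c_\star\in(0,\infty)$ with the following property. Along any sequence $n\to\infty$, the conditioned clusters and the limit tree can be coupled so that, almost surely, the spaces $(K,R/(\kappa n))$ and $\mathcal T$ embed isometrically in a common metric space in which the quenched law of $(X_{\lfloor c_\star n^3t\rfloor})_{t\ge0}$ converges to that of $Y^{\mathcal T}$. Also, $n^{-1}d(o,X_{\lfloor c_\star n^3t\rfloor})$ converges to $d(\rho,Y^{\mathcal T}_t)$ in annealed distribution, locally uniformly in $t$.*

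### 2.2. Results for the incipient infinite cluster

Let $\mathcal K$ be the set of connected subgraphs of $G$ containing $o$. A sequence converges in $\mathcal K$ if, for each $r$, its intrinsic balls $B(o,r)$ are eventually constant. This makes $\mathcal K$ compact.

A bridge of an infinite $K\in\mathcal K$ is a *backbone bridge* if its removal leaves $o$ in a finite component. Backbone bridges are linearly ordered, and we list them as $e_1,e_2,\dots$. Let $\mathcal K_\infty$ be the set of $K$ with infinitely many of them.

**Theorem 2.3.** *There is a probability measure $\mathbf P$ on $\mathcal K_\infty$ such that, for both choices of $\mathcal E_n$, the law of $K$ under $\mathbb P(\cdot\mid\mathcal E_n)$ converges weakly to $\mathbf P$.*

For $x\in K\in\mathcal K_\infty$, let $\Pi(x)$ be the distance from $o$ to the far endpoint of the last backbone bridge separating $x$ from $o$. If there is no such bridge, let $\Pi(x)=0$.

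The *continuum random forest* $\mathcal F$ is the half-line $[0,\infty)$, rooted at $\rho=0$, with trees attached according to a Poisson process of intensity $AV\,dr\otimes\mathbf N$. It carries the sum of their measures. Let $\pi$ be its projection on the half-line.

**Theorem 2.4.** *When $K$ has law $\mathbf P$,*
$$
n^{-1}\big(d(o,X_{\lfloor c_\star n^3t\rfloor}),\ \Pi(X_{\lfloor c_\star n^3t\rfloor})\big)_{t\ge0}\ \longrightarrow\ \big(d(\rho,Y^{\mathcal F}_t),\ \pi(Y^{\mathcal F}_t)\big)_{t\ge0}
$$
*in annealed distribution, for the topology of locally uniform convergence.*

Up to rescaling space and time, the limit does not depend on $G$. It is thus the limit for a regular tree, whose second coordinate is studied in [BCF17].

**Remark 2.5.** Assumption S holds whenever $\tau$ is a bounded operator on $\ell^2(\Gamma)$. This is proved for all Cayley graphs of nonelementary hyperbolic groups in [Hut19]. Further examples, including products of a regular tree of degree at least three with $\mathbb Z^d$, are given in [Hut20]. The preprint [OAI26] proves it for all nonamenable quasi-transitive graphs. With that input, **Theorems 2.1–2.4 hold on every Cayley graph of every nonamenable finitely generated group.**

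**Remark 2.6.** Assumption S also holds on $\mathbb Z^d$ for $d\ge11$ [FH17], where we claim only a new proof. We expect the triangle condition to suffice for all four theorems, but we do not prove this.

### 2.3. Organization of the paper

Section 3 sets up the decomposition into backbone and traps and states our key result, Proposition 3.3. That proposition is proved in Section 4. Section 5 proves Theorems 2.1 and 2.2, and Section 6 proves Theorems 2.3 and 2.4.

## 3. Backbones and traps on a Cayley graph

### 3.1. Preliminaries

We use the BK inequality and the mass transport principle. The latter says that $\sum_xF(o,x)=\sum_xF(x,o)$ for every nonnegative $F$ that is invariant under the diagonal action of $\Gamma$.

Put $\sigma=\tau^2$. Assumption S says that $\sigma(o,\cdot)\in\ell^2(\Gamma)$. It follows that $\tau\le\sigma\le\tau^3\le\tau^4\le C$ entrywise, and that $\tau^4(o,y)\to0$ as $y\to\infty$. In particular $p<1$ and the triangle condition holds.

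Let $\chi(q)=\mathbb E_q|K|$. The triangle condition gives [AN84, BA91, Hut22]
$$
\chi(q)\le \frac{C}{p-q}\quad(q<p),\qquad\quad \mathbb P(|K|\ge v)\le Cv^{-1/2}. \tag{3.1}
$$
We also use two general facts from [AN84]: $\chi(q)\to\infty$ as $q\uparrow p$, and $\mathbb E_q|K|^k\le C_k\chi(q)^{2k-1}$.

The *blocks* of a graph are the components left after deleting all its bridges. Let $J_x$ be the block of $x$, and let $J=J(K)$ be the block of $o$. For $s>0$ define
$$
\Psi^s_n(K)=n^{-2}\sum_{x\in K}e^{-s\,d(o,x)/n},\qquad \Psi_n=\Psi_n^1 .
$$
These are increasing functions of $K$.

**Lemma 3.1.**

*(a) For all $s>0$ and $k\ge1$, $\sup_n n\,\mathbb E(\Psi_n^s)^k<\infty$. Also $\mathbb E|B(o,r)|\le C(r+1)$, and every intrinsic sphere about $o$ has expected size at least $1$.*

*(b) For percolation with parameter $p$ on any subgraph of $G$, any vertex $x$ and any integer $r\ge1$, the radius $\operatorname{rad}_x$ of the cluster of $x$, seen from $x$, satisfies*
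$$
\mathbb P(\operatorname{rad}_x\ge r)\le C/r,\qquad \mathbb P(\operatorname{rad}_x\ge 3r,\ |B(x,3r)|\le v)\le Cv/r^3 .
$$

*(c) $\mathbb E|J|^2<\infty$.*

*Proof.* (a) As in [Sap10], keep each open edge independently with probability $e^{-s/n}$. Vertices $x_1,\dots,x_k$ remain connected to $o$ with conditional probability at least $\prod_i e^{-sd(o,x_i)/n}$. Hence $\mathbb E(n^2\Psi^s_n)^k\le\mathbb E_q|K|^k$ with $q=pe^{-s/n}$. This gives the upper bounds.

For $q<p$, exploring the cluster up to its sphere $\partial B(o,r)$ gives
$$
\chi(q)\le \mathbb E_q|B(o,r-1)|+\chi(q)\,\mathbb E_q|\partial B(o,r)| .
$$
Divide by $\chi(q)$ and let $q\uparrow p$.

(b) This is the argument of [NP08, KN09]. Let $\gamma(r)$ be the supremum of the first probability over subgraphs and vertices. If $|B(x,3r)|\le v$, one of the spheres of radii $r+1,\dots,2r$ has at most $v/r$ vertices. Explore up to the first such sphere. It is nonempty with probability at most $\gamma(r)$. For $\operatorname{rad}_x\ge3r$ to hold, one of its vertices must reach distance $r$ using unexplored edges. So the second probability is at most $(v/r)\gamma(r)^2$.

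By (3.1), $\gamma(3r)\le(v/r)\gamma(r)^2+Cv^{-1/2}$. Take $v=r^2/(6M)$ with $M$ large. Induction over powers of $3$ gives $\gamma(r)\le M/r$ along these powers, and both bounds follow.

(c) Let $x,y\in J$. There is an open closed trail through $o$ and $x$. There are also two edge-disjoint open paths from $y$ to this trail, which we stop when they first meet it, at $a$ and $b$. Any of these may be trivial. The points $a,b$ cut the trail into two arcs, among which $o$ and $x$ are distributed. By BK and mass transport,
$$
\mathbb E|J|^2\le C\sum_b\sigma(o,b)\big[\sigma(o,b)^2+\tau^3(o,b)\tau(o,b)\big]\le C\sum_b\sigma(o,b)^2<\infty. \qquad\square
$$

We record three consequences. For every event $\mathcal A$, Cauchy–Schwarz and (3.1) give respectively
$$
n\,\mathbb E[(\Psi^s_n)^k;\mathcal A]\le C_{k,s}\sqrt{n\mathbb P(\mathcal A)},\qquad n\,\mathbb E\big[(n^{-2}|K|)\wedge\delta\big]\le C\sqrt\delta. \tag{3.2}
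$$
A shortest path from $o$ to a block uses no edge of that block. So, by BK and Lemma 3.1(c), for fixed $M,\varepsilon>0$,
$$
n\,\mathbb P\big(\text{a block with more than $\varepsilon n$ vertices meets }B(o,Mn)\big)\le C_Mn^2\,\mathbb P(|J|>\varepsilon n)\to0 . \tag{3.3}
$$

### 3.2. Gluing clusters

For a finite connected subgraph $H$, let $w(H)$ be the probability that $H$ is a cluster. Put $\lambda=p/(1-p)$.

For two subgraphs $L,L'$, let $N$ be the number of edges of $G$ between their vertex sets. Set $I(L,L')=(1-p)^{-N}$ if they are vertex-disjoint and $N<\infty$, and $I(L,L')=0$ otherwise. Set $I(L_1,\dots,L_m)=\prod_{i<j}I(L_i,L_j)$.

Suppose that $m$ disjoint finite connected subgraphs are joined into a connected graph $L$ by $m-1$ edges. Counting open and closed edges gives
$$
w(L)=\lambda^{m-1}I(L_1,\dots,L_m)\prod_i w(L_i). \tag{3.4}
$$

For any subgraph $L$, finite or not, $w(K)I(L,vK)$ is the probability that $vK$ is the cluster of $v$ in percolation on $G\setminus L$. Hence, for every increasing $f\ge0$,
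$$
\sum_{K\in\mathcal K\text{ finite}}w(K)\,I(L,vK)f(K)\le\mathbb Ef(K). \tag{3.5}
$$

**Prefixes.** A *prefix* is a triple $\mathsf b=(H,u,v)$, where $H\in\mathcal K$ is finite, $u\in H$, and $v\notin H$ is a neighbor of $u$. Put
$$
D_{\mathsf b}(K)=\lambda\,w(H)\,I(H,vK).
$$
This is a bounded function which depends only on which vertices of a fixed finite set belong to $K$. When $D_{\mathsf b}(K)>0$, let $\mathsf b\cdot K=H\cup\{uv\}\cup vK$, and call $K$ the *suffix* of this graph. For finite $K$, (3.4) reads $w(\mathsf b\cdot K)=D_{\mathsf b}(K)w(K)$.

The set $\mathcal K_{\mathsf b}$ of graphs of the form $\mathsf b\cdot K$ is open and closed in $\mathcal K$, and the suffix map is continuous on it. A measure $\mu$ on $\mathcal K$ is *conformal* if, for all prefixes $\mathsf b$ and all bounded measurable $F$,
$$
\int_{\mathcal K_{\mathsf b}}F(\text{suffix of }K)\,\mu(dK)=\int F\,D_{\mathsf b}\,d\mu . \tag{3.6}
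$$

**Joints.** For $m\in\{2,3\}$, a *joint of order $m$* is a tuple $\mathsf c=(H;u_1v_1,\dots,u_mv_m)$. Here $H\in\mathcal K$ is finite, $u_1=o$, all $u_i$ lie in $J(H)$, and the $v_i\notin H$ are distinct neighbors of the $u_i$. By Lemma 3.1(c),
$$
\sum_{\mathsf c}w(H)\,|J(H)|^{3-m}\le|S|^m\,\mathbb E|J|^2<\infty . \tag{3.7}
$$

Any $m$ ordered bridges leaving one block of a cluster define a joint, after a translation. Deleting them leaves the *center* $H$ and $m$ *pieces* $v_iK_i$, with $K_i\in\mathcal K$. In particular, consecutive backbone bridges $e_i,e_{i+1}$ delimit a joint $\mathsf c_i$ of order two. These joints are the traps of [BCF17].

For measures $\mu^1,\dots,\mu^m$ on $\mathcal K$, put
$$
\Omega_{\mathsf c}(\mu^1,\dots,\mu^m)=\lambda^mw(H)\int I(H,v_1K_1,\dots,v_mK_m)\prod_i\mu^i(dK_i).
$$
Mass transport and (3.4) give the following *cutting formula*, for nonnegative translation-invariant $F$:
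$$
\mathbb E\sum_{\substack{\text{joints of $K$ with}\\ o\text{ in the first piece}}}F\;=\;\sum_{\mathsf c}\lambda^mw(H)\sum_{K_1,\dots,K_m}I(H,v_1K_1,\dots,v_mK_m)\prod_iw(K_i)\sum_{y\in K_1}F . \tag{3.8}
$$
On the right, $v_1y$ plays the role of $o$.

### 3.3. Statement of the key result

**Definition 3.2.** A family $\Phi=(\Phi_n)$ of nonnegative functions of finite $K\in\mathcal K$ is a *test sequence* if it satisfies the following two conditions.

- **(T1)** $\Phi_n\le C\Psi_n^s$ for some $C,s>0$.
- **(T2)** For each prefix $\mathsf b$, $\ n\,\mathbb E\big[|\Phi_n(\mathsf b\cdot K)-\Phi_n(K)|;\,D_{\mathsf b}(K)>0\big]\to0$.

We write $\mu_n^\Phi=n\,\mathbb E[\Phi_n(K);K\in\cdot\,]$. These measures have bounded total mass.

Condition (T2) says that $\Phi_n$ ignores the cluster near its root. It is preserved by taking minima. The sequence $\Psi^s$ satisfies it, because a prefix adds boundedly many vertices and changes distances from the root by a bounded amount.

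Let $\ell_i$ be the distance from $o$ to the nearer endpoint of $e_i$.

**Proposition 3.3.** *There is a conformal probability measure $\mathbf P$ on $\mathcal K_\infty$ with the following properties.*

*(a) For every test sequence $\Phi$ and continuous $F$, $\ \mu_n^\Phi(F)=\mathbf E[F]\;n\mathbb E\Phi_n+o(1)$.*

*(b) Let $m\in\{2,3\}$ and let $\Phi^1,\dots,\Phi^m$ be test sequences. Let $h_n\to h$ pointwise on joints of order $m$, with $0\le h_n(\mathsf c)\le|J(H)|^{3-m}$. Then*
$$
\sum_{\mathsf c}h_n(\mathsf c)\,\Omega_{\mathsf c}(\mu_n^{\Phi^1},\dots,\mu_n^{\Phi^m})=\Theta_m(h)\prod_{i}n\mathbb E\Phi^i_n+o(1),
$$
*where $\Theta_m(h)=\sum_{\mathsf c}h(\mathsf c)\,\Omega_{\mathsf c}(\mathbf P,\dots,\mathbf P)<\infty$. This remains true if (T1) is replaced by $\Phi_n\le C(\Psi^s_n)^k$ with $k\ge1$. It also remains true if $\mu_n^{\Phi^m}$ is replaced by $\mathbf P$ and $n\mathbb E\Phi^m_n$ by $1$.*

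*(c) $\mathbf P$-almost surely, $\ell_i/i$ converges to a constant in $[1,\infty)$.*

## 4. Ergodicity of the backbone: proof of Proposition 3.3

A *limit measure* is a subsequential weak limit of $\mu_n^\Phi$, for some test sequence $\Phi$. We will show that all limit measures are proportional.

### 4.1. Properties of limit measures

**Lemma 4.1.** *Let $\mu_n=\mu_n^\Phi$ converge to $\mu$ along a subsequence. Then*
$$
\mu_n(z\in K)\le C\sigma(o,z),\qquad\mu(z\in K)\le C\sigma(o,z). \tag{4.1}
$$
*Moreover, $\mu_n(FF')\to\mu(FF')$ if $F$ is continuous and $F'$ depends only on which vertices of a fixed finite set belong to $K$.*

*Proof.* Let $\tau_r(x,y)$ be the probability that an open self-avoiding path with at least $r$ edges joins $x$ to $y$. Clusters are finite, so $\tau_r\downarrow0$ pointwise.

Suppose that $x\in B(o,t)$ and $2r\le d(o,z)<\infty$. Follow an open self-avoiding path from $z$ until it meets a geodesic from $o$ to $x$, at $y$ say. The paths from $o$ to $y$, from $y$ to $z$ and from $y$ to $x$ are edge-disjoint. One of the first two has at least $r$ edges, and the third has at most $t$. By BK and Lemma 3.1(a),
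$$
\mathbb E\big[|B(o,t)|;\ z\in K,\ d(o,z)\ge2r\big]\le C(t+1)(\tau_r\tau+\tau\tau_r)(o,z).
$$
Since $\Psi_n^s=n^{-2}\int_0^\infty e^{-t}|B(o,tn/s)|\,dt$, we obtain
$$
\mu_n(z\in K,\ d(o,z)\ge2r)\le C(\tau_r\tau+\tau\tau_r)(o,z).
$$
Taking $r=0$ gives the first bound in (4.1). The second follows because $\{z\in K\}$ is open.

The right side tends to $0$ as $r\to\infty$, by dominated convergence. So $F'(K)$ can be replaced by the continuous function $F'(B(o,2r))$, with an error that is small uniformly in $n$ and also under $\mu$. $\square$

**Lemma 4.2.** *Every limit measure is conformal and is carried by $\mathcal K_\infty$.*

*Proof.* For continuous $F$, the left side of (3.6) for $\mu_n$ equals
$$
n\,\mathbb E[D_{\mathsf b}(K)\,\Phi_n(\mathsf b\cdot K)\,F(K)].
$$
By (T2) this is $\mu_n(FD_{\mathsf b})+o(1)$. Lemma 4.1 lets us pass to the limit, which proves conformality.

Let $\mathcal A_{r,r'}$ be the set of graphs having a prefix with $|H|\le r$ and a corresponding suffix with more than $r'$ vertices. This set is open and closed. If $K\notin\mathcal A_{r,r'}$ and $x\in K$, then one of the following holds:

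- $x\in J$;
- $|K|\le r+r'$;
- the first bridge $uv$ between $o$ and $x$ leaves more than $r$ vertices on the side of $o$.

The first two cases contribute $O(1/n)$ to $\mu_n^{\Psi^s}(\mathcal A_{r,r'}^c)$. In the third case, the event $\{u\in J,\ |K|>r\}$ occurs disjointly from a geodesic between $v$ and $x$. By BK its contribution is at most $C\,\mathbb E[|J|;|K|>r]$.

Let $n\to\infty$, then $r'\to\infty$, then $r\to\infty$. We find that $\mu$-almost every $K$ has a prefix with an infinite suffix. By (3.6), a property that holds almost everywhere also holds for every suffix of almost every $K$. Iterating gives infinitely many backbone bridges. $\square$

**Lemma 4.3.** *Let $m\le3$. For $i\le m$, let $(\mu^i_j)_j$ be a subsequence of $(\mu_n^{\Phi^i})_n$ converging to $\mu^i$. The subsequences may differ, and for $i=m$ we also allow a constant sequence equal to a limit measure. For every finite, possibly empty, subgraph $H$ and all vertices $v_1,\dots,v_m$,*
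$$
\int I(H,v_1K_1,\dots,v_mK_m)\prod_i\mu_j^i(dK_i)\ \longrightarrow\ \int I(H,v_1K_1,\dots,v_mK_m)\prod_i\mu^i(dK_i).
$$
*The left side is bounded uniformly in $j$, $H$ and the $v_i$.*

*Proof.* Bound each $\Phi^i_n$ by $C\Psi_n^{s}$, and integrate over $K_1,K_2,\dots$ in turn. At each step apply (3.5), with $L$ the union of $H$ and the remaining pieces. This gives the uniform bound. If the last measure is a limit measure, its final step is the bound $\int I(H,v_mK)\,\mu^m(dK)\le C$, which follows from (3.5) and Lemma 4.1.

For a finite set $\Lambda$, let $\mathcal N_\Lambda$ be the event that some $z\notin\Lambda$ lies in one piece and is within $G$-distance $1$ of another piece. By (4.1), its measure under $\bigotimes_i\mu_j^i$ or $\bigotimes_i\mu^i$ is at most
$$
\epsilon_\Lambda=C\sum_{a\ne b}\ \sum_{z\notin\Lambda}\ \sum_{z':\,d_G(z,z')\le1}\sigma(v_a,z)\,\sigma(v_b,z').
$$
By Assumption S, $\epsilon_\Lambda\to0$ as $\Lambda\uparrow\Gamma$. The function $\Psi_n^s(K)\mathbf 1_{\{z\in K\}}$ is increasing, so the same successive use of (3.5) gives
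$$
\int I\,\mathbf 1_{\mathcal N_\Lambda}\prod_i d\mu_j^i\le C_H\,\epsilon_\Lambda . \tag{4.2}
$$

Fix $\Lambda$. The function $I\mathbf 1_{\mathcal N_\Lambda^c}$ is bounded by a constant depending on $\Lambda$ and $H$. For any finite $\Lambda'\supset\Lambda$, it agrees outside $\mathcal N_{\Lambda'}$ with a function that obeys the same bound and depends on finitely many vertices. Apply Lemma 4.1 and then let $\Lambda'\uparrow\Gamma$. This shows that the integrals of $I\mathbf 1_{\mathcal N_\Lambda^c}$ converge.

Finally let $\Lambda\uparrow\Gamma$, using (4.2) on the left and monotone convergence on the right. $\square$

### 4.2. The two-sided sequence of traps

Let $\mu$ be a nonzero finite sum of limit measures. Define a measure on triples $(K^-,s,K^+)\in\mathcal K_\infty\times S\times\mathcal K_\infty$ by
$$
\nu(dK^-,\{s\},dK^+)=I(K^-,sK^+)\,\mu(dK^-)\,\mu(dK^+).
$$
It is finite by Lemma 4.3.

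A triple with $I>0$ represents the two-ended graph $K^-\cup\{os\}\cup sK^+$ with a distinguished oriented bridge. The bridges separating the two ends delimit a sequence of joints $(\mathsf c_i)_{i\in\mathbb Z}$, where $\mathsf c_0$ follows the distinguished bridge. This sequence takes values in a countable alphabet and determines the triple. Let $\theta$ be its shift, which is invertible.

**Lemma 4.4.** *The shift $\theta$ preserves $\nu$.*

*Proof.* Fix a joint $\mathsf c=(H;ov_1,u_2v_2)$. On $\{\mathsf c_0=\mathsf c\}$ we have $s=v_1^{-1}$ and $K^+=\mathsf b\cdot L$, with $\mathsf b=(H,u_2,v_2)$. By (3.6), the pair $(K^-,L)$ has, with respect to $\mu\otimes\mu$, the density
$$
I(v_1K^-,\mathsf b\cdot L)\,D_{\mathsf b}(L)=\lambda w(H)\,I(H,v_1K^-,v_2L). \tag{4.3}
$$
On $\{\mathsf c_{-1}=\mathsf c\}$ we have $s=u_2^{-1}v_2$ and $K^-=\mathsf b'\cdot L'$, with $\mathsf b'=(u_2^{-1}H,u_2^{-1},u_2^{-1}v_1)$. Apply (3.6) to $K^-$ and translate by $u_2$. The pair $(L',K^+)$ then has density $\lambda w(H)I(H,v_1L',v_2K^+)$.

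The shift maps the first event onto the second, and it is the identity in these coordinates. The two densities agree. $\square$

A Borel set $\mathcal A\subset\mathcal K_\infty$ is a *tail set* if $\mathsf b\cdot K\in\mathcal A\Leftrightarrow K\in\mathcal A$ whenever $\mathsf b\cdot K$ is defined.

**Lemma 4.5.** *If $\mathcal A_1$ and $\mathcal A_2$ are tail sets of positive $\mu$-measure, then $\nu(K^-\in\mathcal A_1,\ K^+\in\mathcal A_2)>0$.*

*Proof.* By (4.1), the $\mu\otimes\mu$-measure of $\{K_1\cap yK_2\ne\emptyset\}$ is at most $C\tau^4(o,y)$. Also, for almost every pair, only finitely many edges of $G$ join $K_1$ to $yK_2$. So for some $y$, the set of $(K_1,K_2)\in\mathcal A_1\times\mathcal A_2$ with $I(K_1,yK_2)>0$ has positive measure.

For such a pair, let $z_0,\dots,z_l$ be a shortest path in $G$ from $K_1$ to $yK_2$. Put
$$
K_1'=z_{l-1}^{-1}\big(K_1\cup\text{the path }z_0\cdots z_{l-1}\big),\qquad K_2'=z_l^{-1}yK_2,\qquad s=z_{l-1}^{-1}z_l .
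$$
Then $I(K_1',sK_2')>0$. Beyond a sufficiently distant backbone bridge, $K_i$ and $K_i'$ have the same suffix. That is, $K_i=\mathsf b_i\cdot L_i$ and $K_i'=\mathsf b_i'\cdot L_i$ for suitable prefixes. In particular $K_i'\in\mathcal A_i$.

There are countably many choices of $(s,\mathsf b_1,\mathsf b_1',\mathsf b_2,\mathsf b_2')$, so one of them works on a set of positive measure. By (3.6), the corresponding set of pairs $(L_1,L_2)$ has positive measure. Since $D_{\mathsf b_i'}(L_i)>0$ on this set, (3.6) shows that the set of pairs $(K_1',K_2')$ has positive measure too. $\square$

**Lemma 4.6.** *The measure $\nu$ is ergodic, and every tail set or its complement is $\mu$-null. Any two nonzero limit measures are proportional.*

*Proof.* Fix a finite word in the alphabet of joints. Let $f^+$ and $f^-$ be its upper frequencies in $(\mathsf c_i)$ as $i\to+\infty$ and as $i\to-\infty$. Then $f^+$ is a function of $K^+$ and $f^-$ is a function of $K^-$. Neither changes when a prefix is added.

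By Birkhoff's theorem for $\theta$ and $\theta^{-1}$, we have $f^+(K^+)=f^-(K^-)$ for $\nu$-almost every triple. By Lemma 4.5, there is therefore no $c$ for which both $\{f^+>c\}$ and $\{f^-<c\}$ have positive $\mu$-measure. The same holds with $f^+$ and $f^-$ exchanged. So both functions are $\mu$-almost everywhere equal to one constant. As this holds for every word, $\nu$ is ergodic.

If $\mathcal A$ is a tail set, the event $\{K^+\in\mathcal A\}$ is $\theta$-invariant, and hence $\nu$-trivial. Lemma 4.5 shows that $\mathcal A$ or its complement is $\mu$-null.

Now take $\mu=\mu_1+\mu_2$, where $\mu_1,\mu_2$ are limit measures, and put $g=d\mu_1/d\mu$. Both $\mu_1$ and $\mu$ are conformal. Hence $g(\mathsf b\cdot K)=g(K)$ for almost every $K$ with $D_{\mathsf b}(K)>0$. It follows that $g(K)$ agrees almost everywhere with the upper limit of $g$ along the successive suffixes of $K$. The level sets of this upper limit are tail sets, so $g$ is constant. $\square$

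### 4.3. Proof of Proposition 3.3

By Lemma 3.1(a), $n\mathbb E\Psi_n\ge1$. Since $\mathcal K$ is compact, there is a nonzero limit measure. Let $\mathbf P$ be its normalization. By Lemma 4.6, every limit measure is a multiple of $\mathbf P$, which proves (a).

For (b), pass to a subsequence along which all the masses $n\mathbb E\Phi^i_n$ converge. Lemma 4.3 gives the convergence of each summand, including when the last measure is $\mathbf P$. Its uniform bound and (3.7) justify dominated convergence.

Suppose only that $\Phi_n\le C(\Psi_n^s)^k$ and that (T2) holds. Then $\Phi_n\wedge t\Psi_n^s$ is a test sequence, and it differs from $\Phi_n$ by at most $C^2(\Psi_n^s)^{2k-1}/t$. This bound is increasing in $K$. By (3.5), (3.7) and Lemma 3.1(a), the truncation changes each side of (b) by $O(1/t)$, uniformly in $n$. Let $t\to\infty$.

For (c), define on joints of order two
$$
h_d(\mathsf c)=1+d_H(u_1,u_2)\le|J(H)| .
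$$
Then $\ell_{i+1}-\ell_i=h_d(\mathsf c_i)$. Take $\mu=\mathbf P$ in Section 4.2. By (4.3), the $\nu$-integral of $h_d(\mathsf c_0)$ is $\Theta_2(h_d)/\lambda<\infty$. By the ergodic theorem, $\ell_i/i$ converges to a finite constant on a tail set of positive $\mathbf P$-measure. By Lemma 4.6 that set has full measure. $\square$

## 5. Convergence results for large clusters: proof of Theorems 2.1 and 2.2

### 5.1. Distance and resistance along the backbone

Put $h_R(\mathsf c)=1+R_H(u_1,u_2)\le h_d(\mathsf c)$. Write $\Theta_d=\Theta_2(h_d)$ and $\Theta_R=\Theta_2(h_R)$.

**Lemma 5.1.** *We have $0<\Theta_R\le\Theta_d$. With $A=1/\Theta_d$ and $\kappa=\Theta_R/\Theta_d$, for all $s>0$ and $t\ge0$,*
$$
a_n(s,t):=\frac1n\,\mathbb E\sum_{x\in K}e^{-(s\,d(o,x)+tR(o,x))/n}\ \longrightarrow\ \frac{A}{s+\kappa t}.
$$

*Proof.* Distance and resistance both add across bridges. Hence $n^{-2}\sum_xe^{-(sd(o,x)+tR(o,x))/n}$ is a test sequence.

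Consecutive bridges between $o$ and $x$ delimit joints of order two. The sum of $h_d$ over these joints differs from $d(o,x)$ by at most $|J_o|+|J_x|$. The same holds for $h_R$ and $R(o,x)$. By mass transport and Cauchy–Schwarz, this discrepancy contributes to $\partial_sa_n$ and $\partial_ta_n$ at most
$$
2\,\mathbb E[|J|\,\Psi_n^s]\le Cn^{-1/2}.
$$

Now apply the cutting formula (3.8). The exponential factorizes over the two pieces, up to a factor at most $1$ which depends only on $\mathsf c$ and $n$ and tends to $1$. Proposition 3.3(b) gives
$$
-\partial_sa_n=\Theta_d\,a_n^2+o(1),\qquad-\partial_ta_n=\Theta_R\,a_n^2+o(1).
$$

Since $R\le d$, Lemma 3.1(a) gives $a_n(s,t)\ge1/(s+t)$. It also shows that $a_n$ and its derivatives are locally bounded, uniformly in $n$. Integrating the derivatives of $1/a_n$, we obtain
$$
\frac1{a_n(s,t)}-\frac1{a_n(s',0)}\ \longrightarrow\ \Theta_d(s-s')+\Theta_Rt .
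$$
As $0<1/a_n(s',0)\le s'$, letting $s'\to0$ gives $1/a_n(s,t)\to\Theta_ds+\Theta_Rt$.

Finally, $a_n(1,0)$ is bounded, so $\Theta_d>0$. Some joint therefore has positive weight, and $\Theta_R>0$. $\square$

By the continuity theorem for Laplace transforms, $n^{-1}\mathbb E\sum_x\delta_{(d(o,x)/n,\,R(o,x)/n)}$ converges vaguely to $A\int_0^\infty\delta_{(r,\kappa r)}\,dr$. In particular $\mathbb E|B(o,n)|\sim An$. Also, for all $M,\varepsilon>0$,
$$
\mathbb E\,\#\{x\in B(o,Mn):|R(o,x)-\kappa d(o,x)|>\varepsilon n\}=o(n). \tag{5.1}
$$

### 5.2. Convergence of moments

Put $V=\Theta_3(1)$ and $\bar d=\mathbf E\deg_K(o)$. Fix $k\ge1$ and numbers $s_{ij}\ge0$ for $0\le i<j\le k$, with $s_{0j}>0$ for all $j$. Let each of $g_1,\dots,g_k$ be either $1$ or $\deg_K(\cdot)/\bar d$. With $x_0=o$, define
$$
\Phi_n(K)=n^{-2k}\sum_{x_1,\dots,x_k\in K}\ \prod_{i}g_i(x_i)\ \exp\Big(-\frac1n\sum_{i<j}s_{ij}\,d(x_i,x_j)\Big). \tag{5.2}
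$$

For $s=\min_js_{0j}$ we have $\Phi_n\le C(\Psi_n^s)^k$. Condition (T2) also holds. Indeed, adding a prefix multiplies each term by $1+O(1/n)$, except for terms with a marked point in $H\cup\{v\}$. These contribute at most $Cn^{-2}(\Psi_n^s)^{k-1}$, because $\Psi_n^s\ge n^{-2}$.

**Lemma 5.2.** *We have $V>0$, and*
$$
n\,\mathbb E\Phi_n\ \longrightarrow\ A^{2k-1}V^{k-1}\sum_{\mathbf t}\int_{\mathbb R_+^{2k-1}}\exp\Big(-\sum_{i<j}s_{ij}\,d_{\mathbf t,l}(i,j)\Big)\,dl . \tag{5.3}
$$
*The sum is over trees $\mathbf t$ with leaves labelled $0,\dots,k$ and all other degrees equal to three. The metric $d_{\mathbf t,l}$ is given by the edge lengths $l$.*

*Proof.* For $k=1$ and $g_1=1$, this is Lemma 5.1. For $g_1=\deg_K/\bar d$, use mass transport to move the degree factor to the root, and apply Proposition 3.3(a).

Let $k\ge2$. Call a tuple *split* if there is a joint of order three whose pieces contain, respectively, $x_0$, $(x_i)_{i\in I_1}$ and $(x_i)_{i\in I_2}$. Here $I_1\ni1$ and $I_2\neq\emptyset$ must partition $\{1,\dots,k\}$. Such a joint is unique, since it sits at the first branching of the marked points in the tree of blocks.

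We first show that the other tuples are negligible. Those with a point outside $B(o,Mn)$ contribute at most $Ce^{-sM/2}$. By (3.2) and (3.3), we may also assume that every block meeting $B(o,Mn)$ has at most $\varepsilon n$ vertices.

Join the marked points by a tree made of geodesics from $o$. It consists of $2k-1$ edge-disjoint segments, possibly trivial, each of length at most $Mn$. If all are longer than $\varepsilon n$, each contains a bridge. The tuple is then split by the bridges nearest to the first branch point on its three segments. By BK and Lemma 3.1(a), the expected number of tuples with a segment of length at most $\varepsilon n$ is $O_k(\varepsilon M^{2k-2}n^{2k-1})$. Let $n\to\infty$, then $\varepsilon\to0$, then $M\to\infty$.

For split tuples with a given partition, apply (3.8). Distances add across bridges. So the summand factorizes into three functionals of the form (5.2), up to a factor at most $1$ which depends only on $\mathsf c$ and $n$ and tends to $1$. They are as follows.

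- The first piece has one marked point, with parameter $\sum_js_{0j}$.
- The piece containing $(x_i)_{i\in I_a}$ keeps the parameters $s_{ij}$ for $i,j\in I_a$. Its root parameters are $s'_{0i}=\sum_{j\notin I_a}s_{ij}$, where $j=0$ is included and $s_{ij}=s_{ji}$.

The degree of the root of a piece changes by one when the bridge is removed. This affects only terms with a marked point at that root, which contribute $o(1)$ by (3.5) and (3.7).

The powers of $n$ match, since $n^{1-2k}=n^{-1}\,n^{1-2|I_1|}\,n^{1-2|I_2|}$. By Proposition 3.3(b) and induction, the limit for this partition is $V$ times the product of the three limits. Summing over partitions gives (5.3).

If $V=0$, then $n\mathbb E\Psi_n^2\to0$. By (3.2), $n\mathbb E\Psi_n\le C\sqrt\delta+\delta^{-1}n\mathbb E\Psi_n^2$ for every $\delta>0$. This contradicts $n\mathbb E\Psi_n\to A>0$. $\square$

Under $\mathbf n$ and the $k$-fold product of Lebesgue measure, the subtree spanned by the root and $k$ labelled points has density $4^{k-1}$ with respect to $\sum_{\mathbf t}dl$ [LG99, Chapter III]. Our normalization of $\mathbf N$ turns this density into $A^{2k-1}V^{k-1}$. Hence the right side of (5.3) equals
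$$
\mathbf N\Big[\int\exp\Big(-\sum_{i<j}s_{ij}\,d(x_i,x_j)\Big)\,m(dx_1)\cdots m(dx_k)\Big],\qquad x_0=\rho. \tag{5.4}
$$

### 5.3. A lower mass bound

Let $\mathbb Q_n=n\,\mathbb E[\Psi_n;\,\cdot\,]$, a finite measure with mass tending to $A$. Let $\mathcal G_n=\mathcal G_n(M,\varepsilon,\delta)$ be the event that
$$
|K|\le Mn^2,\qquad\operatorname{rad}(K)\le Mn,\qquad|B(x,\varepsilon n)|\ge\delta n^2\ \text{ for all }x\in K .
$$

**Lemma 5.3.** *For every $\varepsilon>0$, $\ \lim_{M\to\infty}\lim_{\delta\to0}\limsup_n\mathbb Q_n(\mathcal G_n^c)=0$.*

*Proof.* The first two conditions are handled by (3.1), Lemma 3.1(b) and (3.2). If $\operatorname{rad}(K)\le\varepsilon n/2$ and the third condition fails, then $|K|<\delta n^2$, and (3.2) applies again.

So suppose that $\varepsilon n/2<\operatorname{rad}(K)\le Mn$ and that $|B(x,\varepsilon n)|<\delta n^2$ for some $x$. Put $r=\lfloor\varepsilon n/12\rfloor$. For a vertex $y$ with $d(o,y)=j$, delete all edges touching $B(o,j-1)$. Call $y$ *thin* if, in what remains, its cluster has radius at least $3r$ and its ball of radius $3r$ has at most $\delta n^2$ vertices. Given the states of the deleted edges, $y$ is thin with probability at most $C\delta n^2/r^3$, by Lemma 3.1(b).

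If $d(o,x)\le6r$, then $o$ is thin. Otherwise, the $3r$ vertices at distances $3r,\dots,6r-1$ from $x$ along a geodesic from $o$ are all thin. The expected number of thin vertices in $B(o,Mn)$ is at most $CMn\cdot\delta n^2/r^3$. By Markov's inequality, our event has probability at most $C_{M,\varepsilon}\,\delta/n$. Conclude with (3.2). $\square$

### 5.4. Proof of Theorems 2.1 and 2.2

Let $\mathbf K_n$ be the rooted space $(K,n^{-1}d,o)$ equipped with two measures: $m_n(x)=n^{-2}$ and $m_n'(x)=n^{-2}\deg_K(x)/\bar d$. On measured spaces define the continuous function $\Psi=\int e^{-d(\rho,\cdot)}\,dm$.

**Step 1: the limit under $\mathbb Q_n$.** Lemma 5.3 controls diameters, masses and covering numbers. So the laws of $\mathbf K_n$ under $\mathbb Q_n$ are tight in the GHP topology with two measures. Under any subsequential limit $\mathbb Q$, the measure $m$ has full support almost everywhere.

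The functionals (5.2) are continuous. If all $s_{0j}\ge1$, they are uniformly integrable under $\mathbb Q_n$, by Lemma 3.1(a). Their product with $\Psi_n$ is again of the form (5.2). By Lemma 5.2 and (5.4), they have the same integrals under $\mathbb Q$ as under $\mathbf N[\Psi;\cdot\,]$ with $m'=m$.

These integrals determine the law of the space with the measure $m$. Indeed, (5.3) gives $\mathbf N[\Psi^k]\le C^kk!$, so $\Psi$ has an exponential moment under $\mathbb Q$. Let $\hat m=\Psi^{-1}e^{-d(\rho,\cdot)}m$, and let $F$ be an exponential of a nonpositive linear combination of the distances between the root and $k$ points. The measure
$$
\mathbb Q\big[\Psi^k\,\hat m^{\otimes k}(F);\ \Psi\in\cdot\,\big]
$$
is determined by its moments, which we know. We therefore know the joint law of $\Psi$ and the distance matrix of the root and an i.i.d. sample from $\hat m$. Since $m$ has full support, Gromov's reconstruction theorem [Gro99, Chapter 3½] identifies this law with $\mathbf N[\Psi;\cdot\,]$.

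Next, for rational $s_j\ge0$, put $f_{\mathbf y}(x)=\exp\big(-d(\rho,x)-\sum_{j\le l}s_jd(x,y_j)\big)$. The limit in (5.3) does not depend on the $g_i$. Expanding the square therefore gives
$$
\mathbb Q\Big[\int\Big(\int f_{\mathbf y}\,d(m'-m)\Big)^2\prod_{j\le l}e^{-d(\rho,y_j)}m(dy_j)\Big]=0 .
$$
By continuity and full support, $\int f_{\mathbf y}\,d(m'-m)=0$ for all $\mathbf y$. The Stone–Weierstrass theorem gives $m'=m$.

**Step 2: resistance.** Call a pair $(x,y)$ *bad* if $|R(x,y)-\kappa d(x,y)|>\varepsilon n$. By mass transport and (5.1),
$$
\mathbb E[\#\{\text{bad pairs in }K\};\ \mathcal G_n]\le Mn^2\,\mathbb E\,\#\{y\in B(o,2Mn):(o,y)\text{ is bad}\}=o(n^3).
$$
Suppose that on $\mathcal G_n$ some pair $(x,y)$ has error greater than $5\varepsilon n$. Since $R$ is a metric bounded by $d$, every pair in $B(x,\varepsilon n)\times B(y,\varepsilon n)$ is then bad. There are at least $\delta^2n^4$ such pairs, so this event has probability $o(1/n)$. By (3.2) and Lemma 5.3,
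$$
n^{-1}\max_{x,y}|R(x,y)-\kappa d(x,y)|\to0\quad\text{in }\mathbb Q_n\text{-measure.} \tag{5.5}
$$

**Step 3: conditioning.** Fix $c>0$. If $|K|\ge cn^2$, then $\Psi_n\ge ce^{-\operatorname{rad}(K)/n}$. In all cases $\Psi_n\ge e^{-c}n^{-2}|B(o,cn)|$. The two bounds of Lemma 3.1(b) therefore give
$$
\lim_{t\to\infty}\limsup_n\ n\,\mathbb P\big(\Psi_n<1/t,\ \text{and }|K|\ge cn^2\text{ or }\operatorname{rad}(K)\ge cn\big)=0 . \tag{5.6}
$$
So we may divide by $\Psi_n$ on $\mathcal E_n$. The boundary of $\mathcal E$ is $\mathbf N$-null. Thus, for bounded continuous $F$,
$$
n\,\mathbb E[F(\mathbf K_n);\mathcal E_n]\to\mathbf N[F;\mathcal E],
$$
and (5.5) holds under $\mathbb P(\cdot\mid\mathcal E_n)$. Finally,
$$
\mathbf N(\operatorname{rad}\ge1)=\frac2{AV},\qquad\mathbf N(m(\mathcal T)\ge1)=\sqrt{\frac2{\pi V}} .
$$
This proves Theorem 2.1.

**Step 4: the walk.** We use Croydon's theorem [Cro18, Theorems 1.2 and 7.1] in the following form. Suppose that finite networks, with their resistance metrics and measures of full support, converge in the rooted GHP topology to a compact real tree with a measure of full support. Then the spaces embed isometrically in a common metric space in which the laws of the associated processes converge. Suppose in addition that maps from the networks to $\mathbb R^q$ converge to a continuous map on the tree, uniformly along correspondences realizing the GHP convergence. Then the images of the processes converge too.

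By Steps 1–3, $(K,R/(\kappa n),o,m_n')$ converges in distribution to $(\mathcal T,d,\rho,m)$. The process associated with this network is $X$ run at rate $\kappa\bar d\,n^3$. Put $c_\star=\kappa\bar d$, and apply the theorem after a Skorokhod representation, with the maps $n^{-1}d(o,\cdot)$. The limit is continuous, so the Poisson clock can be replaced by the deterministic one, and the convergence is locally uniform. This proves Theorem 2.2. $\square$

## 6. Convergence results for the IIC: proof of Theorems 2.3 and 2.4

### 6.1. Proof of Theorem 2.3

Let $\phi:[0,\infty)\to[0,1]$ be Lipschitz and vanish on $[0,1/2]$. Let $\phi_n$ be $\phi(|K|/n^2)$ or $\phi(\operatorname{rad}(K)/n)$. Both satisfy (T2), the second because of Lemma 3.1(b). So $\phi_n\wedge t\Psi_n$ is a test sequence.

By Proposition 3.3(a) and (5.6), for continuous $F$,
$$
n\,\mathbb E[F\phi_n]=\mathbf E[F]\;n\mathbb E\phi_n+o(1).
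$$
By the tail asymptotics of Theorem 2.1, we can choose $\phi$ so that $\limsup_n n\,\mathbb E|\phi_n-\mathbf 1_{\mathcal E_n}|$ is arbitrarily small. The theorem follows. $\square$

### 6.2. Comparison of the IIC with a finite cluster

Fix $r>1$ and a Lipschitz probability density $f$ with compact support in $(r+1,\infty)$. For vertices $y,x$ of $K$, let $\beta_n(K,y,x)$ consist of two things:

- the ball $B(y,rn)$, translated by $y^{-1}$;
- the set of its edges that are bridges of $K$ separating $y$ from $x$.

For $K\in\mathcal K_\infty$, define $\beta_n(K,o,\infty)$ in the same way, using the backbone bridges.

**Lemma 6.1.** *Uniformly over functions $F$ with values in $[0,1]$,*
$$
\mathbf E\,F(\beta_n(K,o,\infty))=\frac1{An}\,\mathbb E\sum_{x\in K}f\big(d(o,x)/n\big)\,F(\beta_n(K,o,x))+o(1).
$$

*Proof.* It suffices to prove this along an arbitrary sequence $F_n$. Put
$$
\Phi_n(K)=n^{-2}\sum_{y\in K}f\big(d(o,y)/n\big)\,F_n(\beta_n(K,y,o)).
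$$
Adding a prefix at $o$ does not change $\beta_n(K,y,o)$ when $d(o,y)>rn$. Since $f$ is Lipschitz with compact support, $\Phi$ is a test sequence.

On the IIC, let
$$
\Sigma_n=\frac1n\sum_{i\ge1}h_d(\mathsf c_i)\,f(\ell_i/n).
$$
Cut at $\mathsf c_i$, and apply (3.6) to the prefix ending with $e_{i+1}$. This prefix consists of the center of the joint and a finite first piece, rooted at one of its vertices $y$. Using (3.4) and then Proposition 3.3(b),
$$
\mathbf E\big[\Sigma_nF_n(\beta_n(K,o,\infty))\big]=\sum_{\mathsf c}h_d(\mathsf c)\,\Omega_{\mathsf c}(\mu_n^\Phi,\mathbf P)=A^{-1}n\,\mathbb E\Phi_n+o(1).
$$
By mass transport, $A^{-1}n\,\mathbb E\Phi_n$ is the main term in the statement.

It remains to remove $\Sigma_n$. It is a Riemann sum for $\int f$, so Proposition 3.3(c) gives $\Sigma_n\to1$ almost surely. Taking $F_n=1$ above and using Lemma 5.1 gives $\mathbf E\Sigma_n\to1$. By Scheffé's lemma, $\mathbf E|\Sigma_n-1|\to0$. $\square$

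### 6.3. Proof of Theorem 2.4

Fix a time horizon $T$. Let $Z^n$ and $Z$ denote the two sides of the convergence in Theorem 2.4, restricted to $[0,T]$. Let $U$ be a bounded, uniformly continuous function on paths that vanishes whenever the first coordinate exceeds $r-1$. The quenched expectation of $U(Z^n)$ is then a function of $\beta_n(K,o,\infty)$.

By Lemma 6.1, we may compute its average, up to $o(1)$, on a finite cluster with a marked point $x$, under the measure $(An)^{-1}\mathbb E\sum_xf(d(o,x)/n)$. There $\Pi$ is defined using the bridges between $o$ and $x$. The marginal of this measure on clusters has bounded density with respect to $\mathbb Q_n$. By Step 1 of Section 5.4, the marked space converges to $(\mathcal T,x)$ under
$$
A^{-1}\,\mathbf N(d\mathcal T)\,f(d(\rho,x))\,m(dx). \tag{6.1}
$$
The resistance estimate (5.5) also holds under this measure.

For every vertex $z$, the value $\Pi(z)$ differs from $\frac12\big(d(o,z)+d(o,x)-d(z,x)\big)$ by at most the size of a block. By (3.3), this error is $o(n)$ uniformly in $z$, in probability. So Croydon's theorem applies to the maps $z\mapsto n^{-1}(d(o,z),\Pi(z))$. In the limit, the second coordinate is the projection on the segment from $\rho$ to $x$.

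Bismut's decomposition [DLG05] describes the measure (6.1). The distance $d(\rho,x)$ has density $f$. Given this distance, $\mathcal T$ consists of the segment from $\rho$ to $x$ with trees attached at intensity $4\,dr\otimes\mathbf n$, which in our normalization is $AV\,dr\otimes\mathbf N$. Since $f$ is supported beyond $r$, the ball of radius $r$, with its part of the segment, has the same law as the ball of radius $r$ in $\mathcal F$, with its part of the half-line. The two Brownian motions agree until they leave this ball. Hence the annealed expectation of $U(Z^n)$ converges to that of $U(Z)$.

The locally compact tree $\mathcal F$ has a single end, at infinite distance, so $Y^{\mathcal F}$ is recurrent and does not explode. Taking for $U$ a cutoff function with $r$ large shows that $Z^n$ stays in a bounded set with probability close to one. The restriction on $U$ can therefore be removed, which proves the theorem. $\square$
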